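# Existence of Einstein metrics with skew torsion in all dimensions $n\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed manifold of dimension $n\ge4$ is Einstein with skew torsion in the sense of Agricola and Ferreira, and that the metrics which occur are $C^1$-dense among all metrics. The bound on the dimension is optimal. In particular, there is no Hitchin–Thorpe inequality for these structures. For $n\ge5$ the $\nabla$-scalar curvature can be made a negative constant, and it can be made a positive constant if and only if some metric satisfies $0<\mathrm{Ric}^g<\frac13s^gg$. In high dimensions the torsion can be chosen closed, in any cohomology class. The proofs rest on a convex integration scheme that converges in $C^\infty$ and needs neither ellipticity nor an inverse of the linearized equation. As a by-product, every smooth Riemannian $n$-manifold has smooth local isometric embeddings into $\mathbb R^{n(n+1)/2+1}$.

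## 1 Preliminaries

### 1.1 Introduction

A 3-form $H$ on a Riemannian manifold $(M^n,g)$ defines the metric connection $\nabla=\nabla^g+\frac12H$ with skew torsion $H$. Such connections are adapted to nearly Kähler, Sasakian and $G_2$ geometry, and they encode the flux in string theory. Agricola and Ferreira [AF] call $(M,g,H)$ *Einstein with skew torsion*, or *$\nabla$-Einstein*, if the symmetric part of $\mathrm{Ric}^\nabla$ is proportional to $g$. With $S(H)(X,Y)=\langle X\lrcorner H,Y\lrcorner H\rangle$, this reads
$$\mathrm{Ric}^g-\tfrac12S(H)=f\,g,\qquad f=s^\nabla/n.\tag{1.1}$$
The function $f$ need not be constant, although it is constant for the solutions of their variational problem.

The basic question is which manifolds carry such a structure. In dimension 3 we have $S(H)=|H|^2g$, so only space forms do. Dimensions 4 and 5 look rigid as well. There (1.1) forces the Ricci eigenvalues to have the form $(a,a,a,b)$, respectively $(a,a,b,b,c)$, and no Einstein metric solves (1.1) with $H\neq0$.

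**Outline.** We answer the question for closed manifolds of every dimension.

- *On every closed manifold of dimension $n\geq4$, the $\nabla$-Einstein metrics are $C^1$-dense* (Corollary 2.9 and Theorem 2.11).
- *Let $n\ge5$, prescribe $f$, and put $B=\mathrm{Ric}^g-fg$. Then $g$ is a $C^1$-limit of solutions of (1.1) if $0<B<\frac13(\operatorname{tr}B)g$, and only if the weak inequalities hold* (Theorem 2.8).
- *For $n\ge49$, every class in $H^3(M;\mathbb R)$ contains the torsion of a $\nabla$-Einstein structure* (Theorem 2.13).

The analytic tool is Theorem 2.2, which produces smooth solutions of underdetermined systems from oscillations in non-characteristic directions. It allows other directions to be characteristic, as happens for (1.1) in dimensions 4 and 5. Section 2.2 adapts it to the Ricci tensor, Section 2.3 verifies its algebraic hypothesis, and Section 2.4 proves the existence theorems. The Appendix applies the same scheme to isometric embeddings.

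We do not decide which 4-manifolds admit a solution with *constant* $f$. The bound 49 comes from a crude dimension count.

### 1.2 Earlier work

The examples in [AF] come from Lie groups and from special geometric structures; see also [Fr]. Invariant solutions on several classes of homogeneous spaces were determined in [Ch, CGW, DGP, DOP]. Ferreira [Fe] studied a different four-dimensional Einstein condition with torsion, for which the Hitchin–Thorpe inequality does hold. Harmonic torsion with $f=0$ gives the much more rigid Bismut Ricci flat manifolds [PR, St].

Convex integration is due to Nash [Na] and Gromov [G1], and the language of waves comes from Tartar [Ta]. We use mollification as in [CDS] and Källén's iteration for the amplitudes [Kä]. Our geometric optics expansion is related to the iterated integration by parts in [CHI]. Those schemes give solutions of low regularity, whereas ours converges in $C^\infty$. For flexibility of curvature without torsion see [Lo, Wa]. Theorem 2.8 is also analogous to Burnett's description of high-frequency limits in general relativity [Bu].

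### 1.3 Notations and algebraic identities

Manifolds are connected and all data are smooth. We identify vectors with covectors, write $\mathrm{Sym}$ for the symmetric endomorphisms of $\mathbb R^n$, with $g$ the identity, and put $X\odot Y=X\otimes Y+Y\otimes X$. Our $S(H)$ is half of the tensor $S$ in [AF].

Endomorphisms act on $\Lambda^3$ as derivations. If $Ae_i=a_ie_i$, the monomial $e_{ijk}$ has *weight* $a_i+a_j+a_k$. Let $D_H$ be the differential of $S$ at $H$. For symmetric $A$ and skew $X$,
$$\langle A,S(w)\rangle=\langle A\cdot w,w\rangle=:q_A(w),\qquad\langle A,D_Hw\rangle=2\langle A\cdot H,w\rangle,\qquad D_H(X\cdot H)=[X,S(H)].\tag{1.2}$$
In particular $\operatorname{tr}S(H)=3|H|^2$ and $\operatorname{tr}D_Hw=6\langle H,w\rangle$. The tensor $S(H)$ lies in the convex cone
$$\mathcal C=\{B\in\mathrm{Sym}:\ 0\le B\le\tfrac13(\operatorname{tr}B)\,g\},$$
familiar from the Pauli exclusion principle [Co]. The vertices of $\{x\in[0,1]^n:\sum x_i=3\}$ are 0–1 vectors, so the dual cone $\mathcal C^*$ consists of the $A$ without negative weights. We often use that $b$ is interior to a convex cone if and only if every nonzero element of the dual cone is positive on $b$.

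Finally, let $A\ne0$ have eigenvalues $a_1\le\dots\le a_n$ and $\operatorname{tr}A\le0$, and put $k=\lfloor(n-1)/3\rfloor$. Then $a_1+\dots+a_{3k}<0$, so
$$\text{every partition of }\{1,\dots,3k\}\text{ into triples contains one of negative weight.}\tag{1.3}$$

## 2 Existence of Einstein metrics with skew torsion

### 2.1 Smooth convex integration

In Sections 2.1 and 2.2, $\nabla$ is the Levi-Civita connection. Let $U,Y,F$ be orthogonal representations of $\mathrm O(n)$, and use the same letters for the associated bundles. For a section $v=(u,y)$ of $U\oplus Y$ put $jv=(u,\nabla u,\nabla^2u,y)$, and let $\mathcal J$ be the space in which $jv$ takes its values. For $\xi\neq0$ put
$$\iota_\xi(u,y)=(0,0,-\xi\otimes\xi\otimes u,y)\in\mathcal J.$$

**Definition 2.1.** Let $L:\mathcal J\to F$ be linear, $Q:\mathcal J\to F$ quadratic, and $b\in F$. A vector $\xi\ne0$ is *regular* if $L\iota_\xi$ is onto. A *wave* is an element $\iota_\xi v\in\ker L$ with $\xi$ regular. The triple $(L,Q,b)$ is *flexible* if $b$ is interior to the convex cone generated by $L(Y)$ and the values of $Q$ on waves.

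For a flexible triple we can write $b=\sum_\alpha Q(\iota_{\xi_\alpha}v_\alpha)+Ld$, with $d\in Y$ and finitely many waves whose images under $Q$ span $F$ together with $L(Y)$. By regularity, $v_\alpha$ extends to a smooth function of nearby pairs $(L,\xi_\alpha)$ with values in $\ker L\iota_{\xi_\alpha}$. By the spanning property there are smooth functions $a_\alpha>0$ and $d$ of the nearby data $L,Q,(\xi_\alpha)$, and of $h$ near $b$, such that
$$\sum\nolimits_\alpha a_\alpha^2\,Q(\iota_{\xi_\alpha}v_\alpha)+Ld=h.\tag{2.1}$$
In particular, flexibility is an open condition.

**Theorem 2.2.** *There is an integer $k_0=k_0(n)$ such that, for every compact set $\mathcal K$ of flexible triples and every $\Lambda>0$, some $\eta_0>0$ has the following property.*

*Let $M^n$ be complete with injectivity radius at least $1$. Let $b$ be a section of $F$ and $E$ a fibre-preserving map from the unit ball bundle of $\mathcal J$ to $F$. Assume that the curvature, $b$ and $E$ have bounded derivatives of all orders, those of order $0,\dots,k_0$ being bounded by $\Lambda$. Assume also that, for a constant $0<\eta\le\eta_0$,*
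$$E(z)=-\eta b+Lz+Q(z)+O(|z|^3),$$
*where $(L,Q,b)\in\mathcal K$ in some orthonormal frame at each point. Then $E(jv)=0$ has a smooth solution with $|jv|\le\eta^{1/4}$ and with bounded derivatives of all orders.*

We first isolate the construction of the oscillations. Fix an integer $m\ge1$ and numbers $\nu\ge1$ and $0<\varepsilon\le1$, and put $N=\nu/\varepsilon$. Constants may depend on $m$, but not on $\nu$ or $\varepsilon$. A section $p$ is *slow of size $s$* if $\|p\|_{C^k}\le C_ks\nu^k$ for all $k$, and *slow* if this holds with $s=1$. A linear differential operator is *small* if it maps slow sections of size $s$ to slow sections of size $\varepsilon s$.

Let $\varphi_\alpha$ be real functions on open sets $B_\alpha$, each of which meets a bounded number of the others. The *phases* are the functions $\varphi_\alpha$, $\varphi_\alpha+\varphi_\beta$, and $\varphi_\alpha-\varphi_\beta$ for $\alpha\ne\beta$. We extend $Q$ to a symmetric complex bilinear map.

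**Lemma 2.3.** *Let $\mathcal L,\mathcal D$ be real linear differential operators and $Q$ a slow field of quadratic maps. Assume the following.*

*(a) For each phase $\varphi$ there is a complex linear bundle map $p\mapsto[p]_\varphi$ with*
$$\mathcal L[p]_\varphi=e^{iN\varphi}(\sigma_\varphi+R_\varphi)p,\qquad\mathcal D[p]_\varphi=e^{iN\varphi}(\tau_\varphi+R'_\varphi)p.$$
*Here $R_\varphi,R'_\varphi$ are small, $\sigma_\varphi,\tau_\varphi$ are slow bundle maps, and $\sigma_\varphi$ has a slow right inverse $\sigma_\varphi^+$.*

*(b) There are slow sections $v_\alpha\in\ker\sigma_{\varphi_\alpha}$, and real $a_\alpha(x,h)$ and $d(x,h)$ defined for $|h-b(x)|\le r_0$. These are slow in $x$ together with their $h$-derivatives, and $a_\alpha$ is supported in $B_\alpha$. For every section $h$ in this range,*
$$\sum\nolimits_\alpha a_\alpha(h)^2\,Q(\tau_{\varphi_\alpha}v_\alpha,\overline{\tau_{\varphi_\alpha}v_\alpha})+\mathcal L\,d(h)=h.$$

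*If $h$ is slow, $|h-b|\le r_0/2$, and $\varepsilon$ is small enough, then there are real sections $w_1,w_2$ with*
$$\mathcal Lw_1=O(\varepsilon^m),\qquad\mathcal Lw_2+Q(\mathcal Dw_1)=h+O(\varepsilon^m).$$
*For some slow $h'$, both $w_1$ and $w_2-d(h')$ are locally sums of boundedly many terms $\operatorname{Re}[p]_\varphi$ with $p$ slow.*

*Proof* — Put $G_\varphi=\sigma_\varphi^+\sum_{k<m}(-R_\varphi\sigma_\varphi^+)^k$. This differential operator preserves slowness and size, and
$$(\sigma_\varphi+R_\varphi)G_\varphi=1-(-R_\varphi\sigma_\varphi^+)^m.\tag{2.2}$$
For slow real functions $a=(a_\alpha)$ supported in the $B_\alpha$, set
$$w_1=\sqrt2\sum\nolimits_\alpha\operatorname{Re}\big[a_\alpha v_\alpha-G_{\varphi_\alpha}R_{\varphi_\alpha}(a_\alpha v_\alpha)\big]_{\varphi_\alpha}.$$
Then $\mathcal Lw_1=O(\varepsilon^m)$ by (2.2). Moreover $\mathcal Dw_1=\sqrt2\sum\operatorname{Re}(e^{iN\varphi_\alpha}z_\alpha)$, where $z_\alpha-a_\alpha\tau_{\varphi_\alpha}v_\alpha$ is a small operator applied to $a_\alpha$. Therefore
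$$Q(\mathcal Dw_1)=\sum_\alpha a_\alpha^2\,Q(\tau_{\varphi_\alpha}v_\alpha,\overline{\tau_{\varphi_\alpha}v_\alpha})+T(a,a)+\sum_\varphi\operatorname{Re}(e^{iN\varphi}p_\varphi).$$
The last sum runs over phases, the $p_\varphi$ are slow, and the bilinear operator $T$ maps sizes $s,s'$ to size $\varepsilon ss'$.

Define $h_0=h$ and $h_{k+1}=h-T(a(h_k),a(h_k))$. By induction and the mean value formula, $h_{k+1}-h_k$ is slow of size $\varepsilon^{k+1}$. Hence $h_0,\dots,h_{m+1}$ stay in the permitted range. Take
$$a=a(h_m),\qquad w_2=d(h_m)-\sum\nolimits_\varphi\operatorname{Re}[G_\varphi p_\varphi]_\varphi.$$
By (b) and (2.2), up to $O(\varepsilon^m)$ we have
$$\mathcal Lw_2+Q(\mathcal Dw_1)=h_m+T(a,a)=h+(h_m-h_{m+1}).\qquad\square$$

*Proof of Theorem 2.2* — *Step 1: the phases.* Put $L_z=dE(z)$ and $Q_z=\frac12d^2E(z)$. Cover $M$ with bounded overlap by balls of a small fixed radius, and choose cut-off functions with bounded derivatives and $\sum\chi_i^2=1$. By compactness of $\mathcal K$, one of finitely many decompositions (2.1) applies on each ball, with $\xi_\alpha=d\varphi_\alpha$ and $\varphi_\alpha$ linear in normal coordinates.

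Multiply the $a_\alpha$ by $\chi_i$ and $d$ by $\chi_i^2$, and add. We obtain (2.1) on all of $M$ for $L_z,Q_z$, whenever $|z|\le r_0$ and $|h-b|\le r_0$. Here $r_0=r_0(\mathcal K,\Lambda)>0$.

Colour the indices by a bounded set of integers $c(\alpha)$, so that distinct indices with intersecting balls have different colours. For a large constant $K$, multiply $\varphi_\alpha$ by $K^{c(\alpha)}$ and the $U$-component of $v_\alpha$ by $K^{-2c(\alpha)}$. This preserves (2.1). The differential of every phase now spans a line close to that of some $d\varphi_\alpha$, so it is uniformly regular.

*Step 2: improving an approximate solution.* Write $\mathcal E(v)=E(jv)$ and $|v|_k=\|u\|_{C^{k+2}}+\|y\|_{C^k}$. In this step $\eta$ denotes an arbitrary small number. Suppose that $\mu\ge1$ and
$$|v|_0\le r_0/2,\qquad|v|_m\le\mu^m,\qquad|\mathcal E(v)+\eta b|\le\eta^{11/10}.\tag{2.3}$$
Put $\eta'=\eta^{4/3}$ and $\mu'=\mu\eta^{-6/m}$. We claim that if $\eta$ is below a threshold $\eta^*(m)$ independent of $\mu$, there is $v'$ with
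$$|v'-v|_0\le\eta^{1/3},\qquad|v'|_k\le\mu'^k\quad(1\le k\le m+1),\qquad|\mathcal E(v')+\eta'b|\le\eta'^{11/10}.\tag{2.4}$$

Let $\varepsilon=\eta^{2/m}$, $\nu=\mu/\varepsilon$ and $N=\nu/\varepsilon$. Take standard smoothing operators $J_\nu$, so that
$$\|J_\nu p\|_{C^{l+k}}\le C\nu^k\|p\|_{C^l},\qquad\|p-J_\nu p\|_{C^l}\le C\nu^{-k}\|p\|_{C^{l+k}}.$$
Put $\tilde v=J_\nu v$ and $h=-\eta^{-1}J_\nu\mathcal E(v)-\eta^{1/3}b$. Both $z=j\tilde v$ and $h$ are slow, and $|h-b|\le C(\eta^{1/10}+\varepsilon)$. The chain rule and interpolation give $\|\mathcal E(v)\|_{C^m}\le C\mu^m$. Since $\varepsilon^m=\eta^2$, it follows that
$$|\tilde v-v|_0\le C\eta^2,\qquad\mathcal E(\tilde v)=-\eta h-\eta'b+O(\eta^2).\tag{2.5}$$

Apply Lemma 2.3 with $\mathcal L=L_zj$, $\mathcal D=j$, $Q=Q_z$ and
$$[(p_U,p_Y)]_\varphi=e^{iN\varphi}(N^{-2}p_U,\,p_Y).$$
Hypothesis (a) holds with $\tau_\varphi=\iota_{d\varphi}$ and $\sigma_\varphi=L_z\iota_{d\varphi}$, and (b) is Step 1. We get $w_1,w_2$ with $|w_i|_k\le C_kN^k$. For $v'=\tilde v+\eta^{1/2}w_1+\eta w_2$, Taylor's formula gives
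$$\mathcal E(v')=\mathcal E(\tilde v)+\eta^{1/2}\mathcal Lw_1+\eta\big(\mathcal Lw_2+Q(jw_1)\big)+O(\eta^{3/2})=-\eta'b+O(\eta^{3/2}).$$
As $\eta'^{11/10}=\eta^{22/15}$ and $\mu'=N/\varepsilon$, all constants are absorbed for small $\eta$. This proves (2.4).

For fixed $m$, the argument uses only finitely many derivatives of the data. Let $k_0$ be the number used for $m=1$. Then $\eta^*(1)$ depends only on $\mathcal K$ and $\Lambda$.

*Step 3: convergence.* Start with $v=0$, $\mu=1$, $m=1$, and iterate Step 2. This gives $v_q$, $\mu_q$, $m_q$ and $\eta_q=\eta^{(4/3)^q}$, where we raise $m$ by one whenever the new $\eta_q$ is below $\eta^*(m+1)$. The process continues indefinitely if $\eta\le\eta^*(1)$ and $\sum\eta_q^{1/3}\le\min(\eta^{1/4},r_0/2)$. These conditions define the threshold in the theorem.

Since $m_q\to\infty$,
$$\log\mu_q=\sum_{i<q}\frac6{m_i}\log\frac1{\eta_i}=o\Big(\log\frac1{\eta_q}\Big).$$
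For fixed $k$ and large $q$, interpolation between the orders $0$ and $2k$ gives $|v_{q+1}-v_q|_k\le C_k\eta_q^{1/6}\mu_{q+1}^k$, which is summable. So $v_q$ converges in every $C^k$ to a solution. $\square$

### 2.2 Perturbing the Ricci tensor

Let $(M,g)$ be closed. We use positive weights $\rho,\ell$ in one of two settings.

1. $M^\circ=M$, $\ell=1$, and $\rho$ is arbitrary.
2. $M^\circ=M\setminus\{o\}$, the metric is flat near $o$, and there $\rho=e^{-1/r}$ and $\ell=r^2$, where $r$ is the distance to $o$. This is needed only for $n=4$.

A tensor field $T$ on $M^\circ$ is *tame* if every $\ell^k\nabla^kT$ is bounded. A metric is *admissible* if it is uniformly equivalent to $g$ and equals $g+\rho^2\ell^2T$ with $T$ tame. Admissible metrics, and fields $\rho T$ with $T$ tame, extend smoothly to $M$. In the first setting both conditions are vacuous.

Fix a function $f$ with $\rho^{-2}f$ tame. For admissible $g_0$ put
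$$\mathcal R(g_0)=2\rho^{-2}(\mathrm{Ric}^{g_0}-fg_0).$$
Thus $\mathcal R(g_0)=S(H)$ is equation (1.1) for the torsion $\rho H$. When the metric changes, we carry tensors along by the positive symmetric bundle isometry between the old and the new metric.

The Bianchi identity enters through the surjection
$$\beta_\xi:\mathrm{Sym}\to\mathbb R^n,\qquad\beta_\xi B=B\xi-\tfrac12(\operatorname{tr}B)\xi.$$
Let $\Psi=(\Psi',\Psi''):Y\to\mathrm{Sym}\oplus\mathbb R^k$ be a polynomial map of degree at most two, with quadratic part $\Psi^{(2)}$. Call $\xi$ *regular at $y$* if
$$(\beta_\xi\,d\Psi'_y,\ d\Psi''_y):Y\to\mathbb R^n\oplus\mathbb R^k$$
is onto, and then call the elements of its kernel *waves*. Let $\mathcal Q(\Psi,y)$ be the convex cone generated by $\operatorname{im}d\Psi_y$ and the values of $\Psi^{(2)}$ on waves.

**Proposition 2.4.** *Let $\mathcal K$ be a compact set of triples $(\Psi,y,b)$ with $b\in\operatorname{int}\mathcal Q(\Psi,y)$. There is $\eta_0>0$, depending only on $\mathcal K$, with the following property. Let $g_0$ be admissible, and let $\Psi,y,b$ be tame fields taking values in $\mathcal K$ in suitable $g_0$-orthonormal frames. Suppose that*
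$$(\mathcal R(g_0),0)=\Psi(y)+\eta b,\qquad0<\eta\le\eta_0.$$
*Then $(\mathcal R(g'),0)=\Psi(y')$ for an admissible $g'$ arbitrarily $C^1$-close to $g_0$ and a tame $y'$ with $|y'-y|\le\eta^{1/4}$.*

*Proof* — For a large constant $s$ let $\hat g=s^2\ell^{-2}g_0$, and identify its tensor bundles with those of $g_0$ through orthonormal frames. This metric is complete and has bounded geometry: in the second setting, inversion shows that its end is asymptotically Euclidean. The tame fields are exactly those with bounded $\hat g$-derivatives of all orders. As $s\to\infty$, the injectivity radius tends to infinity. The curvature and its derivatives tend to zero, as do the derivatives of positive order of $\Psi,y,b$.

Put $g'=g_0+s^{-2}\rho^2\ell^2u$. The formula for the difference of two Ricci tensors gives
$$\mathcal R(g')=\mathcal R(g_0)+P(\hat\nabla^2u)+E_s(u,\hat\nabla u,\hat\nabla^2u).$$
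Here $E_s(0)=0$, the map $E_s$ tends to zero in every $C^k$ on the unit ball bundle, and $P$ is linear with
$$P(-\xi\otimes\xi\otimes u)=|\xi|^2u-\xi\odot u\xi+(\operatorname{tr}u)\,\xi\otimes\xi.$$
Splitting $u$ along $\mathbb R\xi\oplus\xi^\perp$ shows that the image of this symbol is $\ker\beta_\xi$.

Consider $E=\Psi(y+\dot y)-(\mathcal R(g'),0)$ as a function of $j(u,\dot y)$. Then $E(0)=-\eta b$. If $E_s$ is omitted, the cone of Definition 2.1 contains $\mathcal Q(\Psi,y)$. Hence, for large $s$, the triples of $E$ lie in a compact set of flexible triples determined by $\mathcal K$. The derivatives up to order $k_0$ are also bounded in terms of $\mathcal K$ alone. Theorem 2.2 gives a solution, and $\|g'-g_0\|_{C^1}=O(1/s)$. $\square$

**Remark 2.5.** There is a version for closed forms. Let $\rho=\ell=1$, $\Psi=S$ and $y=H$. Let $\mathcal Q^{\rm cl}(H)$ be the convex cone generated by the $S(w)$ with $w\in\xi\wedge\Lambda^2$ and $\beta_\xi D_Hw=0$, for those $\xi$ with $\beta_\xi D_H(\xi\wedge\Lambda^2)=\mathbb R^n$. With this cone in place of $\mathcal Q$, Proposition 2.4 holds with $H'-H$ exact.

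Indeed, apply Theorem 2.2 with $Y=0$ and the unknown $(u,p)\in\mathrm{Sym}\oplus\Lambda^3$, where $H'=H+s^{-2}d\delta^{g_0}p$. The symbol of $d\delta$ has image $\xi\wedge\Lambda^2$, and the dependence of $S$ on $g'$ is absorbed into $E_s$.

### 2.3 The algebra of 3-forms

The next result supplies enough waves at every nonzero 3-form, however degenerate.

**Proposition 2.6.** *Let $n\ge4$ and $H\ne0$. Let $A\in\mathrm{Sym}\setminus\mathcal C^*$ satisfy $A\cdot H=0$. Then for infinitely many lines $\mathbb R\xi$ there is a 3-form $w$ with*
$$w\perp H,\qquad(D_Hw)\xi=0,\qquad q_A(w)<0.$$
*If $n\ge5$, then $\xi$ can be chosen regular, that is, with $\beta_\xi D_H$ onto.*

*Proof* — Write $S=S(H)$, $q=q_A$ and $\mathfrak k=\{C\in\mathrm{Sym}:C\cdot H\in\mathbb RH\}$. Every $C\in\mathfrak k$ commutes with $S$, because $\langle C,[X,S]\rangle=2\langle C\cdot H,X\cdot H\rangle=0$ for skew $X$. Choose an orthonormal basis with $Ae_i=a_ie_i$ and $Se_i=s_ie_i$.

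*Step 1: decomposable forms.* If $H$ is decomposable, we may assume $H=e_{123}$. The image of $D_H$ is spanned by $S$ and the $e_i\odot e_\alpha$ with $i\le3<\alpha$. Split $\xi=\xi'+\xi''$ accordingly, and suppose both parts are nonzero. Then $\beta_\xi$ maps the span of the $e_i\odot e_\alpha$ onto $(\xi'-\xi'')^\perp$, while
$$\langle\beta_\xi S,\xi'-\xi''\rangle=\tfrac12(3|\xi''|^2-|\xi'|^2).$$
So $\xi$ is regular if this number is nonzero.

Let $w$ be a monomial of negative weight. Then $w\perp H$, and $D_Hw$ is zero or some $\pm e_i\odot e_\alpha$. Every $\xi\perp e_i,e_\alpha$ will do, and for $n\ge5$ the generic such $\xi$ is regular. This also settles $n=4$. From now on, $n\geq5$ and $H$ is not decomposable.

*Step 2: special vectors.* Call $\xi\ne0$ *special* if $\xi\odot X\in\mathfrak k$ for some $X\ne0$. By (1.2), $\xi$ is non-special exactly when $w\mapsto(D_Hw)\xi$ maps $H^\perp$ onto $\mathbb R^n$. So the non-special vectors are regular and form a Zariski open set. On this set
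$$K_\xi=\{w\perp H:(D_Hw)\xi=0\}$$
varies continuously and has codimension $n$ in $H^\perp$.

Let $W_0=\{v:v\lrcorner H=0\}$ and $W_1=\{v:v\wedge H=0\}$. Since $H$ is not decomposable, $\dim W_0\le n-5$ and $\dim W_1\le1$. We claim:

(∗) *A special vector $\xi\notin W_0+W_1$ is an eigenvector of $S$, and $\xi\lrcorner H$ is decomposable.*

Let $\xi,X$ be unit vectors with $\xi\odot X\in\mathfrak k$, and put $c=\langle\xi,X\rangle$. If $c=\pm1$, then $\xi\in W_0\cup W_1$. Otherwise $\xi\odot X$ has eigenvectors $e_\pm=\xi\pm X$ with eigenvalues $c\pm1$, and it vanishes on $V=\{\xi,X\}^\perp$. Its weights on
$$\Lambda^3V,\qquad e_+\wedge e_-\wedge V,\qquad e_\pm\wedge\Lambda^2V$$
are $0$, $2c$ and $c\pm1$. If $H$ lies in one of these four spaces, then $e_\pm\in W_0\cup W_1$, so $\xi\in W_0+W_1$. The only other possibility is $c=0$ and $H=\xi\wedge X\wedge v+H'$ with $v\in V$ and $H'\in\Lambda^3V$. This proves (∗).

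Now let $P$ be a subspace of codimension two. We claim:

(∗∗) *If $\xi\lrcorner H$ is nonzero and decomposable for all $\xi\in P\setminus0$, then $H=v\wedge\omega$ for a unit vector $v$ and $\omega\in\Lambda^2v^\perp$.*

For $n=5$ every 3-form has this shape. For $n\ge6$ we use the classical fact that a linear space of decomposable 2-forms of dimension at least four has a common factor $v$. Write $H=v\wedge\omega+H'$ with $H'\in\Lambda^3v^\perp$. Then $\xi\lrcorner H'=0$ for all $\xi\in P\cap v^\perp$. This subspace has codimension at most two in $v^\perp$, so $H'=0$.

Suppose that all of $P\setminus0$ is special. As $\dim P>\dim(W_0+W_1)$, statement (∗) shows that $P$ lies in an eigenspace $V_1$ of $S$ with nonzero eigenvalue, and that (∗∗) applies. Since $\omega$ has rank at least four, $v$ spans an eigenspace of $S$, and the other nonzero eigenvalues have even multiplicity. After scaling we are in the *exceptional case*
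$$H=v\wedge\langle J\cdot,\cdot\rangle,\qquad J^2=-1\text{ on }V_1,\qquad J=0\text{ on }V_1^\perp,\qquad P\subset V_1\subset v^\perp.\tag{2.6}$$
Here $\xi'+tv$ is non-special for $0\ne\xi'\in V_1$ and $t\ne0$, by (∗). Thus non-special vectors always exist, and they are dense.

It suffices to find one non-special $\xi$ for which $q$ takes a negative value on $K_\xi$. **Assume instead that $q\ge0$ on $K_\xi$ for every non-special $\xi$.**

*Step 3: rotations.* Let $w_{ij}=X_{ij}\cdot H\perp H$, where $X_{ij}$ is the infinitesimal rotation $e_i\mapsto e_j\mapsto-e_i$. By (1.2) and $A\cdot H=0$,
$$\begin{gathered}D_Hw_{ij}=(s_i-s_j)\,e_i\odot e_j,\qquad A\cdot w_{ij}=(a_j-a_i)(e_i\odot e_j)\cdot H,\\ q(w_{ij},w)=(a_j-a_i)(D_Hw)_{ij}.\end{gathered}\tag{2.7}$$
In particular the $w_{ij}$ with $i<j$ are pairwise $q$-orthogonal.

We show that $q(w_{ij})\ge0$. If $P=\{e_i,e_j\}^\perp$ contains a non-special $\xi$, then $w_{ij}\in K_\xi$ and we are done. Otherwise (2.6) holds, say with $v=e_i$. Choose a unit vector $\xi'\in V_1$ orthogonal to $e_j$ and $Je_j$. The form $w'=v\wedge e_j\wedge J\xi'$ is orthogonal to $H$, and
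$$D_Hw'=e_j\odot\xi'+Je_j\odot J\xi'.$$
Hence $w_{ij}-t(s_i-s_j)w'\in K_{\xi'+tv}$. Letting $t\to0$ gives $q(w_{ij})\ge0$.

*Step 4: if $s_i=s_j$ and $a_i\ne a_j$, then $C=e_i\odot e_j$ annihilates $H$.* Suppose not. Since $C\cdot H\perp H$, we have $C\notin\mathfrak k$. By (2.7), $w_{ij}$ is a null vector of the semidefinite form $q|_{K_\xi}$, so $C\cdot H\perp K_\xi$. This means that
$$\text{for each non-special }\xi\text{ there is }X\ne0\text{ with }C-\xi\odot X\in\mathfrak k.\tag{2.8}$$
Then $\xi\odot X$ commutes with $S$, so the span of $\xi$ and $X$ is $S$-invariant. Taking $\xi$ generic, we see that $S$ has at most two eigenvalues.

Suppose there are two, and split $\xi=\xi'+\xi''$ into eigenvectors. Commutation forces $X$ to be a multiple of $\xi'-\xi''$. Thus $\xi'\otimes\xi'-\xi''\otimes\xi''\in\mathfrak k+\mathbb RC$ for generic $\xi$, hence for all $\xi$. In particular $(e_k\otimes e_k)\cdot H\in\mathbb RH+\mathbb R\,C\cdot H$ for each $k$. Both $H$ and $(e_k\otimes e_k)\cdot H$ lie in the kernel of $A$, whereas $C\cdot H$ lies in its image by (2.7). So every $e_k\otimes e_k$ belongs to $\mathfrak k$. Then $H$ is a monomial, a contradiction.

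It remains to treat $S\in\mathbb Rg$. Then $\operatorname{tr}A=0$, because $\langle A,S\rangle=0$. Also $H$ has no linear factor, because a unit factor $v$ has $S(v,v)=|H|^2$. Hence $n\ge6$.

If $n\ge7$, averaging (1.3) over all partitions gives at least $\frac1k\binom{3k}3=\binom{3k-1}2>n$ monomials of negative weight. Their span lies in $H^\perp$ and so meets $K_\xi$ nontrivially, a contradiction.

Let $n=6$. Choose a 3-plane on which $H$ is maximal and apply the singular value decomposition. In an auxiliary orthonormal basis we get
$$H=\lambda e_{123}+p_1e_{156}+p_2e_{264}+p_3e_{345}+\mu e_{456}.$$
The condition $S\in\mathbb Rg$ gives $p_1^2=p_2^2=p_3^2$, $p_1\mu=0$ and $\lambda^2=p_1^2+\mu^2$. Up to scale, $H$ is therefore the sum of the volume forms of two orthogonal 3-planes, or the real part of the standard complex volume form.

Let $J$ be the reflection with these planes as eigenspaces, respectively the complex structure. It is orthogonal and is determined up to sign by the line $\mathbb RH$ [Hi]. So it commutes with $\mathfrak k$, and in particular with $A$. In the first case we choose the $e_i$ to be eigenvectors of $J$ as well.

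By Step 2, for every vector $x$ there is a non-special $\xi\perp x,Jx$. Then (2.8) gives $C(x,x)=C(Jx,Jx)$, so $C$ commutes with $J$. Thus $C$ is a traceless endomorphism of one of the 3-planes, or a traceless Hermitian matrix. In both cases $C\cdot H=0$, a contradiction.

*Step 5: conclusion.* Let $w$ be a monomial of negative weight. The entry $(D_Hw)_{ij}=\langle(e_i\odot e_j)\cdot H,w\rangle$ vanishes if $a_i=a_j$, by comparison of weights. By Step 4 it therefore vanishes whenever $s_i=s_j$. By (2.7) there is a linear combination $w'$ of the $w_{ij}$ with $D_Hw'=D_Hw$. Then $w-w'$ lies in every $K_\xi$ and is $q$-orthogonal to $w'$. Step 3 gives
$$q(w)=q(w')+q(w-w')\ge0,$$
which is false. $\square$

### 2.4 Construction of $\nabla$-Einstein manifolds

#### 2.4.1 Approximate solutions

We deform a given curvature tensor towards $S(H)$ while keeping $|H|=1$. An auxiliary field with values in a sphere absorbs the degeneracies of this constraint.

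**Proposition 2.7.** *Let $n\ge4$. Suppose that $\bar S=\mathcal R(g)$ takes values in $\mathcal C$ and has trace $3$, and that $M^\circ$ carries a tame unit 3-form. Let $\kappa>0$ and $0<t<1$. Then there are an admissible metric $g'$, arbitrarily $C^1$-close to $g$, and tame fields $H,Z$ with $|H|=1$, $|Z|\le1$ and*
$$\mathcal R(g')=tS(H)+(1-t)\bar S+(1+t)\kappa Z.$$

*Proof* — For $y=(H,Z,\zeta)\in\Lambda^3\oplus\mathrm{Sym}\oplus\mathbb R$ put
$$\Psi_t(y)=\big(tS(H)+(1-t)\bar S+(1+t)\kappa Z,\ |H|^2-1,\ |Z|^2+\zeta^2-1\big),$$
$$b(y)=-\partial_t\Psi_t(y)=\big(\bar S-S(H)-\kappa Z,\,0,\,0\big).$$
We must solve $(\mathcal R(g'),0)=\Psi_t(y)$. For a small $t_0>0$, a solution is given by $g'=g$, the given unit form $H$, and
$$Z=\frac{t_0(\bar S-S(H))}{(1+t_0)\kappa},\qquad\zeta=\sqrt{1-|Z|^2}.$$

We claim that $b(y)\in\operatorname{int}\mathcal Q(\Psi_t,y)$ whenever $t\in[t_0,1]$, $\bar S\in\mathcal C$ has trace 3, and $|H|^2=|Z|^2+\zeta^2=1$. These data form a compact set, and $\Psi_t=\Psi_{t+\eta}+\eta b$. Granting the claim, Proposition 2.4 lets us increase $t$ by a fixed amount, and finitely many applications finish the proof.

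Let $(A,c,c')\ne0$ be nonnegative on $\mathcal Q(\Psi_t,y)$. It annihilates $\operatorname{im}d\Psi_t$, which means
$$tA\cdot H+cH=0,\qquad(1+t)\kappa A+2c'Z=0,\qquad c'\zeta=0.$$
Hence $c'\ne0$, $\zeta=0$, $|Z|=1$ and $A\ne0$. Moreover the annihilator of $\operatorname{im}d\Psi_t$ is the line through $(A,c,c')$. It follows that $\xi$ is regular unless $A$ lies in the image of the adjoint of $\beta_\xi$, that is, unless $A=\xi\odot X-\langle\xi,X\rangle g$ for some $X$. This equation determines $\xi\odot X$, so it excludes at most two lines.

The wave $(0,0,1)$ shows that $c'>0$, and thus $\langle A,Z\rangle<0$. Next, $A'=A+\frac c{3t}g$ annihilates $H$. If $A'\notin\mathcal C^*$, Proposition 2.6 gives a wave $(w,0,0)$ with
$$0\le t\,q_A(w)+c|w|^2=t\,q_{A'}(w)<0.$$
So $A'\in\mathcal C^*$. Since $\bar S-S(H)$ is traceless and $\langle A',S(H)\rangle=0$,
$$\langle(A,c,c'),b\rangle=\langle A',\bar S\rangle-\kappa\langle A,Z\rangle>0.$$
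This proves the claim. $\square$

#### 2.4.2 The case $n\ge5$

**Theorem 2.8.** *Let $(M^n,g)$ be closed with $n\ge5$. Let $f\in C^\infty(M)$ and $B=\mathrm{Ric}^g-fg$.*

1. *If $0<B<\frac13(\operatorname{tr}B)g$, then $g$ is a $C^1$-limit of smooth metrics that solve (1.1), with this function $f$ and with smooth nowhere vanishing torsion.*
2. *If $g$ is a $C^1$-limit of solutions of (1.1) with this function $f$, then $0\le B\le\frac13(\operatorname{tr}B)g$.*

*Proof* — (1) Use the first setting of Section 2.2 with $\rho^2=\frac23\operatorname{tr}B$. Then $\bar S=\mathcal R(g)$ has trace 3, and its values have a compact $\mathrm O(n)$-invariant neighbourhood $\mathcal B\subset\operatorname{int}\mathcal C$. A unit 3-form exists because $\binom n3>n$.

For $H\ne0$, an element $A$ of the dual cone of $\mathcal Q(S,H)$ satisfies $A\cdot H=0$, and $q_A\ge0$ on waves. By Proposition 2.6 it lies in $\mathcal C^*$. Hence $\operatorname{int}\mathcal C\subset\operatorname{int}\mathcal Q(S,H)$. Let $\eta$ be small enough for Proposition 2.4, applied to
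$$\mathcal K=\{(S,H,b):\tfrac12\le|H|\le1,\ b\in\mathcal B\}.$$
Now apply Proposition 2.7 with $t=1-\eta$ and with $\kappa$ much smaller than $\eta$. It gives
$$\mathcal R(g')=S(\sqrt t\,H)+\eta b,\qquad b=\bar S+(1+t)\kappa\eta^{-1}Z\in\mathcal B.\tag{2.9}$$
Proposition 2.4 turns this into a solution of $\mathcal R(g'')=S(H'')$ with $|H''-\sqrt tH|\le\eta^{1/4}$. The required torsion is $\rho H''$.

(2) Each approximating metric $g_i$ satisfies the weak inequalities, because $S(H)\in\mathcal C$. Evaluate them on a fixed vector field and integrate against a nonnegative test density. After one integration by parts, the integrals involve only $g_i$ and its first derivatives. So the inequalities pass to the limit. $\square$

**Corollary 2.9.** *Let $M^n$ be closed with $n\ge5$.*

1. *The $\nabla$-Einstein metrics with nowhere vanishing torsion and constant $s^\nabla<0$ are $C^1$-dense in the space of all metrics.*
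2. *$M$ has a $\nabla$-Einstein structure with constant $s^\nabla>0$ if and only if it has a metric with $0<\mathrm{Ric}^g<\frac13s^gg$. In that case it also has one with $s^\nabla=0$.*

*Proof* — For (1), take $f$ to be a very negative constant and use $g\in\operatorname{int}\mathcal C$. If $\mathrm{Ric}^g\in\operatorname{int}\mathcal C$, we may take $f$ to be zero or a small positive constant. Conversely, (1.1) with $f>0$ gives $\mathrm{Ric}^g\in fg+\mathcal C\subset\operatorname{int}\mathcal C$. $\square$

**Example 2.10.** The condition in (2) holds for the following closed manifolds.

- Every positive Einstein manifold of dimension at least 5. Thus the symmetric part of $\mathrm{Ric}^\nabla$ can be made to vanish on all of them, in even as well as odd dimensions. The construction in [AF] requires an Einstein–Sasaki structure.
- Every compact homogeneous space of dimension at least 6 with finite fundamental group. Its standard metric satisfies $\frac14g\le\mathrm{Ric}^g\le\frac12g$ [Be, Chapter 7].
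- Every product $N\times S^3$ where $N$ has positive Ricci curvature. It suffices to take the sphere small.

#### 2.4.3 The case $n=4$

Here the torsion is dual to a vector field, so it may be forced to vanish somewhere. We concentrate its zeros at one point.

**Theorem 2.11.** *On every closed 4-manifold, the $\nabla$-Einstein metrics are $C^1$-dense in the space of all metrics. The torsion can be chosen to vanish at exactly one point.*

*Proof* — In normal coordinates at a point $o$ we have $g=\delta+O(r^2)$. After a $C^1$-small change we may therefore assume that $g$ is flat near $o$.

Choose $f\in C^\infty(M)$ equal to $-\frac38e^{-2/r}$ near $o$, and so negative elsewhere that $B=\mathrm{Ric}^g-fg\in\operatorname{int}\mathcal C$ on $M^\circ=M\setminus\{o\}$. With $\rho^2=\frac23\operatorname{tr}B$ we are in the second setting of Section 2.2, and $\bar S=\frac34g$ near $o$.

The complement of a ball around $o$ has the homotopy type of a 3-complex, so the rank four bundle $\Lambda^3$ has a unit section there. Extend it constantly along the radii to obtain a tame unit form. Thus Proposition 2.7 applies.

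For the last correction use $\Psi(H,\phi)=S(H)+\phi g$ with $\phi\in\mathbb R$. We claim that $\mathcal Q(\Psi,(H,0))=\mathrm{Sym}$ for $H\ne0$. Otherwise the dual cone contains some $A\ne0$, and then $A\cdot H=0$ and $\operatorname{tr}A=0$. We may assume that $H=e_{123}$ and that $A$ is diagonal, with $a_1+a_2+a_3=0=a_4$ and $a_1>0$.

The vector $\xi=e_1+e_4$ is regular, by Step 1 of the proof of Proposition 2.6. For $w=e_{234}$ we have $D_Hw=e_1\odot e_4$ and $\beta_\xi(D_Hw+g)=0$. So $(w,1)$ is a wave, while $q_A(w)=-a_1<0$. This contradiction proves the claim.

As in the proof of Theorem 2.8, we obtain (2.9) and apply Proposition 2.4. The result is $\mathcal R(g'')=S(H'')+\phi g''$ with $H''$ and $\phi$ tame and $H''$ nowhere zero. This is (1.1) for the torsion $\rho H''$ and the function $f+\frac12\rho^2\phi$. All these data extend smoothly across $o$. $\square$

**Remark 2.12.** In dimensions 4 and 5, $C^1$ cannot be replaced by $C^2$ in the density statements. A $C^2$-limit of solutions still has a multiple Ricci eigenvalue at every point.

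#### 2.4.4 Closed torsion

**Theorem 2.13.** *Let $M^n$ be closed with $n\ge49$. Every class in $H^3(M;\mathbb R)$ contains a form $H$ that solves (1.1) with $f=-1$ for some metric.*

*Proof* — Put $k=\lfloor(n-1)/3\rfloor\ge16$. For $1\le t\le k$ put $p=3k-2t+2\ge18$ and $q=p-t$. The triples $(t,p-1,p)$ partition $\{1,\dots,3k\}$. Let $A\ne0$ have $\operatorname{tr}A\le0$. By (1.3) there is a $t$ such that all monomials in $V\wedge\Lambda^2W$ have negative weight, where $V\subset W$ are spanned by the first $t$ and the first $p$ eigenvectors.

*A stable exact form.* Call a 3-form *unstable* if it vanishes on $V\wedge\Lambda^2W$ for some flag $V\subset W$ of one of these types. This notion does not involve a metric. For a fixed flag it imposes
$$\binom t3+\binom t2q+t\binom q2=t\Big(\frac{(t-1)(t-2)}6+\frac{q(p-2)}2\Big)$$
linear conditions. The flags have dimension $tq+p(n-p)$. Since $n-p\le2t+1$, this dimension plus $n$ is at most $t(5q+2t+5)$. As $p\ge18$, the number of conditions exceeds that bound by at least $t(t^2-33t+296)/6>0$.

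So the unstable forms have codimension greater than $n$. Finitely many exact forms span all fibres of $\Lambda^3$. By Sard's theorem, a generic linear combination $H_0$ of them is nowhere unstable.

*A metric.* We follow Kempf and Ness [KN]. At each point consider $|H_0|^2$ as a function of the scalar product, with fixed volume element. Along every geodesic in the space of such scalar products it is a sum of exponentials with positive coefficients. Exponents of both signs occur, because $H_0$ is not unstable. The function is therefore proper, with positive definite Hessian. Its unique minimum depends smoothly on the point and satisfies $S(H_0)\in\mathbb Rg$. After a conformal change, $S(H_0)=2g$.

*Waves.* We claim that $g\in\operatorname{int}\mathcal Q^{\rm cl}(H)$ whenever $S(H)=2g$. For $|\xi|=1$ and $\alpha\in\Lambda^2\xi^\perp$ one computes
$$\langle\beta_\xi D_H(\xi\wedge\alpha),X\rangle=\big\langle\alpha,\,(X-2\langle X,\xi\rangle\xi)\lrcorner H\big\rangle.$$
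If this map is not onto, then $\xi$ divides $X\lrcorner H$ for some unit vector $X$. Hence $|X\lrcorner\xi\lrcorner H|=|X\lrcorner H|=|\xi\lrcorner H|$, so $\xi\lrcorner H$ is decomposable. Since $H$ has no linear factor, (∗∗) shows that this fails for generic $\xi$.

Now let $A\ne0$ have $\operatorname{tr}A\le0$. Then $q_A$ is negative definite on $e_1\wedge\Lambda^2W$, which has dimension $\binom{p-1}2>n$. So for generic $\xi$ near $e_1$ there is $w\in\xi\wedge\Lambda^2$ with $\beta_\xi D_Hw=0$ and $q_A(w)<0$. Every nonzero element of the dual cone thus has positive trace, which proves the claim.

Finally let $H_1$ represent the given class. Put $g_s=s^2g$ and $H_s=s^3\sqrt{1-\eta}\,H_0+H_1$, and take $f=-1$, $\rho=1$. As $s\to\infty$, in orthonormal frames we have $H_s\to\sqrt{1-\eta}\,H_0$, and $\mathcal R(g_s)=S(H_s)+\eta b$ with $b\to2g$. Fix $\eta$ small and then $s$ large. Remark 2.5, applied to a compact neighbourhood of $\{(H,2g):S(H)=2g\}$, gives the solution. $\square$

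## A Appendix: Smooth local isometric embeddings

Put $s_n=n(n+1)/2$. By the Janet–Cartan theorem, analytic metrics have local isometric embeddings into $\mathbb R^{s_n}$. For arbitrary smooth metrics the classical dimension is $s_n+n$ [Gr, GR]. The dimension $s_n$ has been reached in low dimensions under curvature hypotheses; see [BGY, HH]. The problem of approaching the Janet dimension in the smooth category is discussed in [G2]. To our knowledge, the following is new for $n\ge5$.

**Theorem A.1.** *Every point of a smooth Riemannian $n$-manifold has a neighbourhood with a $C^\infty$ isometric embedding into $\mathbb R^{s_n+1}$.*

*Proof* — Let $n\ge2$. We use one classical fact from the Janet–Burstin theory [GR], [HH, §1.1]. The flat metric near $0\in\mathbb R^{n-1}$ has an analytic isometric embedding $G$ into $\mathbb R^{(n-1)+s_{n-1}}=\mathbb R^{s_n-1}$ that is *free*, meaning that its first and second derivatives are linearly independent. Then $F_0(x',x_n)=(G(x'),x_n,0)$ induces the flat metric $\delta$ near $0\in\mathbb R^n$.

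For an immersion $F$, split $p=p^\top+p^\perp\in\mathbb R^{s_n+1}$ into tangential and normal parts, and put
$$\sigma_\xi p=\xi\odot\langle dF,p\rangle-2\langle\partial^2F,p^\perp\rangle\in\mathrm{Sym}.$$
For $F=F_0$ this map is onto when $\xi=dx_n$, because $G$ is free. Its kernel contains the last basis vector $e$ for every $\xi$.

Choose $\xi_1,\dots,\xi_{s_n}$ near $dx_n$ such that the $\xi_\alpha\otimes\xi_\alpha$ form a basis of $\mathrm{Sym}$. Rescale them by distinct powers of a large constant, and put $\varphi_\alpha=\langle\xi_\alpha,x\rangle$. On a small closed ball $\Omega$ about $0$, and for all $F$ that are $C^2$-close to $F_0$, the map $\sigma_{d\varphi}$ is then uniformly onto for every phase $\varphi$.

Let $v_\alpha$ be the projection of $e$ to $\ker\sigma_{\xi_\alpha}$, normalized by $|v_\alpha^\perp|=1$. Put $b=\sum\xi_\alpha\otimes\xi_\alpha$. For $h$ near $b$, define $a_\alpha(h)>0$ by $h=\sum a_\alpha(h)^2\,\xi_\alpha\otimes\xi_\alpha$.

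Choose coordinates for the given metric with $g(0)=\delta$, and put $g_r(x)=g(rx)$. These metrics converge to $\delta$ in $C^\infty(\Omega)$ as $r\to0$. Set
$$\mathcal E(F)=\langle dF,dF\rangle-g_r,\qquad v=F-F_0,\qquad|v|_k=\|v\|_{C^{k+2}(\Omega)}.$$
We claim that (2.3) again implies (2.4) for $\eta\le\eta^*(m)$, uniformly for small $r$, provided that
$$m\ge1800,\qquad\mu\le\eta^{-1/100}.\tag{A.1}$$
Condition (A.1) is inherited by the next stage, since $\mu'=\mu\eta^{-6/m}\le\eta^{-1/75}=\eta'^{-1/100}$.

Define $\varepsilon,\nu,N,\tilde v,h$ as in Step 2 of the proof of Theorem 2.2, using an extension operator to smooth on $\Omega$. Then (2.5) holds for $\tilde F=F_0+\tilde v$, whose 2-jet is slow. Apply Lemma 2.3 with all $B_\alpha=\Omega$, with $d=0$, and with
$$(\mathcal Lw)_{ij}=\langle\partial_i\tilde F,\partial_jw\rangle+\langle\partial_j\tilde F,\partial_iw\rangle,\qquad\mathcal Dw=N^{-1}dw,\qquad Q(z)_{ij}=\langle z_i,z_j\rangle,$$
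$$[p]_\varphi=e^{iN\varphi}\big((iN)^{-1}p^\top+p^\perp\big).$$
The splitting is taken along $\tilde F$. For normal fields $w$ we have exactly $\mathcal Lw=-2\langle\partial^2\tilde F,w\rangle$. So (a) holds with the symbol $\sigma_{d\varphi}$ above and $\tau_\varphi p=i\,d\varphi\otimes p^\perp$. Hypothesis (b) is the definition of the $a_\alpha$.

We obtain $w_1,w_2$ with $\|w_i\|_{C^k}\le C_kN^k$. Put
$$F'=\tilde F+\eta^{1/2}N^{-1}w_1+\eta w_2.$$
Since $N\le\mu'\le\eta^{-1/75}$,
$$\|F'-\tilde F\|_{C^{k+2}}\le C_k(\eta^{1/2}N+\eta N^2)N^k\le C_k\eta^{2/5}N^k,$$
$$\mathcal E(F')=-\eta'b+O(\eta^{3/2}N+\eta^2N^2).$$
As $\frac32-\frac1{75}>\frac{22}{15}$, the claim follows.

Start with $m=1800$, $\mu=1$ and $F=F_0\circ(1-\eta b)^{1/2}$, which induces the metric $\delta-\eta b$. Fix $\eta$ small, and then $r$ so small that $|g_r-\delta|\le\eta^{11/10}$. Then (2.3) and (A.1) hold. Step 3 of the proof of Theorem 2.2 gives a smooth limit $F$ with $\mathcal E(F)=0$. The map $x\mapsto rF(x/r)$ is an isometric immersion of $g$, and hence an embedding near $0$. $\square$
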